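\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\newcounter{alph}
\renewcommand{\thealph}{\Alph{alph}}

\newtheorem{theo}[alph]{Theorem}
\newtheorem{coro}[alph]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\ve{\varepsilon}
\def\vf{\varphi}
\def\la{\langle}
\def\ra{\rangle}

\newcommand{\dive}{\operatorname{div}}
\newcommand{\dv}{\operatorname{dv}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[High energy spectra and coverings of orbifolds]{High energy spectra and coverings \\ of negatively curved orbifolds}
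\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectrum of a periodic Schr\"odinger operator
on the universal covering of a closed, negatively curved orbifold
contains a half-line and is purely absolutely continuous there.
As an application, we prove the Bethe--Sommerfeld conjecture in negative curvature:
the lift of a Schr\"odinger operator to the universal covering has only finitely many spectral gaps.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{intro}

The behaviour of the bottom of the spectrum under Riemannian coverings is governed by amenability.
This discovery is due to Brooks \cite{Br},
and Ballmann and Polymerakis \cite{BP} established it for Schr\"odinger operators on orbifolds.
Much less is known about the spectrum above its bottom
once the group of the covering is far from abelian.
For a Schr\"odinger operator with a periodic potential on Euclidean space, there are two basic facts:
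its spectrum is purely absolutely continuous and, in dimension at least two, contains a half-line.
We show that, at high energies, both facts hold on the universal covering
of every closed orbifold of negative curvature.

Let $O$ be a closed and connected Riemannian orbifold of dimension $m\ge2$
with negative sectional curvature.
Then $O=\Gamma\backslash X$, where $X$ is a Hadamard manifold
and $\Gamma$ a discrete, cocompact group of isometries of $X$.
Let $E\to X$ be a Hermitian vector bundle of finite rank with a metric connection $\nabla$,
and let $V$ be a smooth field of Hermitian endomorphisms of $E$.
We call the Schr\"odinger operator
\begin{align}\label{schro}
	S=\nabla^*\nabla+V
\end{align}
\emph{periodic} if each $\gamma\in\Gamma$ is covered by a unitary automorphism of $E$
which preserves $\nabla$ and $V$.
We call it \emph{rational} if, in addition,
there is a group $\hat\Gamma$ of such automorphisms which maps onto $\Gamma$ with finite kernel.
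A periodic operator is essentially self-adjoint on $C^\infty_c(X,E)$.
We write $S$ also for its closure and $\sigma(S)$ for the spectrum.

The lift of a scalar Schr\"odinger operator $\Delta+V$ on $O$ is rational,
and so is the Hodge-Laplacian on differential forms.
A magnetic Schr\"odinger operator with $\Gamma$-invariant field and potential is always periodic.
It is rational if the class of its multiplier in $H^2(\Gamma,U(1))$ has finite order.

\begin{theo}\label{main}
Let $O=\Gamma\backslash X$ be a closed, negatively curved orbifold of dimension at least two,
and let $S$ be a periodic Schr\"odinger operator on $X$.
Then there is a number $\Lambda$ such that
\begin{enumerate}
\item\label{half}
$[\Lambda,\infty)\subseteq\sigma(S)$;
\item\label{abco}
the spectrum of $S$ in $[\Lambda,\infty)$ is purely absolutely continuous.
\end{enumerate}
\end{theo}

For periodic potentials on $\R^m$, absolute continuity is due to Thomas \cite{Th}.
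The existence of a half-line in the spectrum is the Bethe--Sommerfeld conjecture,
which Parnovski \cite{Pa} proved in all dimensions $m\ge2$; see \cite{PS} for magnetic potentials
and \cite{Ku} for the history of both problems.
These proofs depend on Floquet theory, which is not available for our groups.

On Hadamard manifolds, absence of eigenvalues or of singular spectrum
has been obtained by Xavier \cite{Xa}, Donnelly and Garofalo \cite{DG},
and Ballmann, Mukherjee, and Polymerakis \cite{BMP}, among others.
These results need sign, decay, or constancy conditions,
for instance on the mean curvature of spheres or horospheres,
which cannot be expected of a general periodic metric.
Karp and Peyerimhoff \cite{KP} estimate the lengths of spectral gaps on real hyperbolic spaces.
As far as we know, both parts of Theorem~\ref{main} are new
already for general periodic potentials on the hyperbolic plane.

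The restriction to high energies is necessary.
Deep potential wells produce any finite number of gaps \cite{MS},
and Landau levels and square integrable harmonic forms on the hyperbolic plane are eigenfunctions.
Moreover, the curvature assumption cannot be replaced by word hyperbolicity of $\Gamma$.
For example, the discrete series of the simply connected group $\operatorname{Spin}(4,1)$
gives rise to arbitrarily large eigenvalues of the Laplacian of its standard left-invariant metric.
We make no claim about the type of the spectrum below $\Lambda$,
and our proof does not give an explicit value of $\Lambda$.

Theorem~\ref{main}.\ref{abco} is a consequence of a resolvent estimate,
which is of the same order in $k$ as the one for the Euclidean Laplacian.

\begin{theo}\label{lap}
For $S$ as in Theorem~\ref{main}, there is a $k_0>0$ with the following property.
For each bounded domain $\Omega\subseteq X$, there is a constant $C_\Omega$ such that
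\begin{align*}
	\|1_\Omega(S-k^2-i\eta)^{-1}1_\Omega\|\le C_\Omega/k
\end{align*}
for all $k\ge k_0$ and $0<\eta\le1/k$.
\end{theo}

Br\"uning and Sunada \cite{BS} showed that gaps cannot accumulate at finite energies
if the traces of the non-zero projections over the reduced $C^*$-algebra of the group
are bounded away from zero.
Their argument does not limit the number of gaps at high energies.
Together with Theorem~\ref{main}.\ref{half}, it gives the following.

\begin{coro}\label{beso}
If $S$ as in Theorem~\ref{main} is rational, then $\sigma(S)$ has only finitely many gaps.
\end{coro}

For magnetic Schr\"odinger operators on the hyperbolic plane,
this is the generalized Bethe--Sommerfeld conjecture considered by Marcolli and Mathai \cite{MM}.
For irrational magnetic fields, Theorem~\ref{main} still confines all gaps to a bounded interval.

Consider now a scalar Schr\"odinger operator on $O$ and its lift $S$ to $X$.
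For a connected Riemannian covering $O_1=\Gamma_1\backslash X$ of $O$,
let $S_1$ be the lift to $O_1$,
and let $R(O_1)$ be the supremum of the radii of balls in $X$ which project injectively to $O_1$.

\begin{coro}\label{cove}
With $\Lambda$ as in Theorem~\ref{main}, we have:
\begin{enumerate}
\item\label{cova}
if $R(O_1)=\infty$, then $[\Lambda,\infty)\subseteq\sigma(S_1)$;
\item\label{covb}
if $(O_n)$ is a sequence of coverings with $R(O_n)\to\infty$,
then each non-empty open interval in $[\Lambda,\infty)$ meets $\sigma(S_n)$ for all large $n$.
\end{enumerate}
\end{coro}

The first assertion applies whenever the limit set of $\Gamma_1$ is not the whole sphere at infinity,
in particular to all geometrically finite coverings of infinite volume.

The idea of the proof is as follows.
A gap at $k^2$, or a failure of the resolvent estimate,
produces a solution which carries almost no flux to infinity.
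By convexity, such a solution is, at most places,
the sum of an outgoing and an incoming spherical wave with slowly varying amplitudes.
Using $\Gamma$, we find two translates of it whose amplitudes nearly agree on a fixed ball,
while their centres are seen in slightly different directions.
We then test their Wronskian against $e^{\mp ik(r_1-r_2)}$,
where $r_1$ and $r_2$ are the distances to the centres.
This separates outgoing from incoming waves
and shows that the amplitudes are nearly orthogonal, a contradiction.

The convexity estimate is of the kind introduced by Morawetz \cite{Mo} and used in \cite{Xa,DG}.
Proving resolvent bounds by contradiction and compactness is a familiar strategy; see \cite{Bu}.
That exponential branching can protect absolutely continuous spectrum
is known from Klein's work on trees \cite{Kl}.
The new step is the comparison of a solution with its own translates.

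\subsection{Structure of the paper}
Section~\ref{secdis} collects what we need about distance functions.
In Section~\ref{secrad}, we show that solutions are almost radial.
Their amplitudes are introduced in Section~\ref{secamp}
and compared in Section~\ref{secort}.
Section~\ref{secper} contains the main estimate,
and Section~\ref{secpro} the proofs of the results stated above.

\section{Preliminaries on distance functions}
\label{secdis}

We scale the metric so that the sectional curvature of $X$ lies in $[-b^2,-1]$.
We fix $x_0\in X$ and $D\ge1$ such that the translates of the open ball $B=B_D(x_0)$ cover $X$,
and we set $B'=B_{2D}(x_0)$.
For each $\gamma\in\Gamma$, we fix an automorphism of $E$ as in the definition of periodicity
and use it to pull back sections, $u\mapsto\gamma^*u$.
By cocompactness, $V$, the curvature tensors $R$ of $X$ and $R^E$ of $E$,
and their covariant derivatives are bounded.

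\emph{Convention}:
The letter $C$ denotes positive constants which depend only on $X$, $\Gamma$, $S$,
and choices declared to be fixed.
Hermitian products are linear in the first argument.

For a point $o\in X$, called the \emph{centre}, we write
\begin{align*}
	r=d(o,\cdot),\qquad p=\nabla r,\qquad U=\nabla p,\qquad h=\dive p=\tr U.
\end{align*}
The restriction of $\nabla$ to directions perpendicular to $p$ is denoted by $\nabla^\perp$.
We have $Up=0$ and, by Hessian comparison,
\begin{align}\label{hess}
	1\le\coth r\le U\le b\coth(br)\qquad\text{on $p^\perp$.}
\end{align}
Let $\vf_t$ be the flow of $p$.
By \eqref{hess}, $\vf_{-t}$ contracts vectors in $p^\perp$ at least by the factor $e^{-t}$
and volumes at least by the factor $e^{-(m-1)t}$, for $t\ge0$.

\begin{lem}\label{third}
On $\{r\ge1\}$, we have $|\nabla U|\le C$ and $|p(ph)|\le C$.
\end{lem}

\begin{proof}
The Riccati equation $\nabla_pU=-U^2-R(\cdot,p)p$ bounds $\nabla_pU$.
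Its trace is $ph=-|U|^2-\Ric(p,p)$, and one further derivative gives the second assertion.

Let $v\perp p$ be a Jacobi field along a ray from $o$ with $[p,v]=0$.
Then $|v|'\ge|v|$ by \eqref{hess}.
Differentiating the Riccati equation, we see that the symmetric endomorphism $A=\nabla_vU$ satisfies
\begin{align*}
	\nabla_pA=-AU-UA+O(|v|).
\end{align*}
Since $U\ge0$, this yields $|A|'\le C|v|$.
At $r=1$, we have $|A|\le C|v|$ by cocompactness.
Now $\int_1^r|v|\le|v(r)|$, and hence $|A|\le C|v|$ for all $r\ge1$.
\end{proof}

Suppose that a sequence of centres $o_n$ leaves every bounded set.
By Lemma~\ref{third}, a subsequence of $r_n-r_n(x_0)$ converges in $C^2_{\loc}$.
The limit $r$ is a Busemann function of a point $\xi$ at infinity,
and $-p(y)=-\nabla r(y)$ is the direction of the ray from $y$ to $\xi$.
The flow of $p$ is then defined for all times and has the contraction properties above.

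\begin{lem}\label{angle}
For two centres $o_1$ and $o_2$, let $q=p_1-p_2$.
If $x\ne o_1,o_2$ and $|q(x)|\le1$, then, along the flow of $p_1$,
\begin{align*}
	|q(\vf_tx)|\le2e^{-t}|q(x)|
	\quad\text{and}\quad
	r_2(\vf_tx)\ge r_2(x)+\max\{0,t-1\}
\end{align*}
for all $t\ge0$.
\end{lem}

\begin{proof}
The derivative of $r_2(\vf_tx)$ is $c=\la p_1,p_2\ra=1-|q|^2/2$, and $c(0)\ge1/2$.
By \eqref{hess}, $c'=\la U_2p_1,p_1\ra\ge1-c^2$.
Thus $c$ does not decrease, and $\kappa=(1-c)/(1+c)$ satisfies $\kappa'\le-2\kappa$.
Since $|q|^2/4\le\kappa\le|q|^2/3$, we get $|q(\vf_tx)|^2\le\frac43e^{-2t}|q(x)|^2$.
Both assertions follow.
\end{proof}

Given a centre $o$, we define the \emph{excess} of a pair of points by
\begin{align*}
	\ex(z,y)=r(z)+d(z,y)-r(y)\in[0,2d(z,y)].
\end{align*}
It vanishes if $z$ lies on the segment $[o,y]$.
We set $M=(m-1)b$.

\begin{lem}\label{count}
For all $o,y\in X$, $0<\ve\le1/2$, and $T\ge0$, we have:
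\begin{enumerate}
\item\label{cnta}
$\sum_{\gamma\in\Gamma}e^{-\ve r(\gamma x_0)}e^{-d(\gamma x_0,y)-M\ex(\gamma x_0,y)}\le Ce^{-\ve r(y)}$;
\item\label{cntb}
$\sum_{\gamma\in\Gamma}e^{-\ve r(\gamma x_0)}e^{-M\ex(\gamma x_0,y)}\le C/\ve$;
\item\label{cntc}
at most $C$ elements $\gamma$ satisfy $\ex(\gamma x_0,y)\le4D$ and $|d(\gamma x_0,y)-T|\le2D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z=\gamma x_0$ have distance $\ell$ to $[o,y]$,
and let its nearest point on $[o,y]$ have distance $t$ to $o$.
Since the nearest point projection does not increase distances,
$r(z)\ge t$ and $d(z,y)\ge r(y)-t$.
By Gromov hyperbolicity, $\ex(z,y)\ge2\ell-C$; see \cite[Chapter III.H]{BH}.
By volume comparison, there are at most $Ce^{Mj}$ elements $\gamma$
with $t\in[i,i+1)$ and $\ell\in[j,j+1)$.
Summing over $j\ge0$ and $0\le i\le r(y)$ gives the first two assertions.
In the third, $\ell\le C$ and $|r(y)-t-T|\le C$.
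\end{proof}

\section{Solutions are almost radial}
\label{secrad}

In this section, the centre is $x_0$.
We fix a smooth section $u_0\ne0$ of $E$ over $\partial B$.
For $k\ge2$, we consider the equation
\begin{align}\label{equa}
	(S-k^2-i\eta)u=f\qquad\text{on $Y$}
\end{align}
in the following two situations:
\begin{enumerate}[label=(\Roman*)]
\item
$Y=X$, $0<\eta\le1/k$, and $f\in C^\infty_c(B,E)$;
\item
$Y=X\setminus B$, $\eta=0$, $f=0$, and $u|_{\partial B}\in\C u_0$.
\end{enumerate}
By a \emph{solution} we mean a section $u$ as in (I) or (II)
which is smooth on $Y$, with $u$ and $\nabla u$ square integrable.
The first case will give the resolvent estimate, the second the absence of gaps.
We set
\begin{align}\label{dens}
	\omega=|u|^2+|\nabla^\perp u|^2+k^{-2}|\nabla u|^2.
\end{align}
Note that there is no factor $k^{-2}$ in front of the tangential derivative.
We use the slowly decreasing weight $w=(\cosh r)^{-1/k^2}$,
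which lies between $e^{-r/k^2}$ and $2e^{-r/k^2}$,
and write $\|u\|_w^2=\int_Yw|u|^2$.

\begin{lem}\label{mora}
If $k$ is sufficiently large, then every solution satisfies
\begin{align}
	\int_Yw\,\omega+k^2\int_Yw\sech^2r\,|u|^2&\le C(\|u\|_w^2+\|f\|^2),\label{mor1}\\
	\eta\int_Y|u|^2&\le Ck^{-1}\|f\|(\|u\|_w+\|f\|).\label{mor2}
\end{align}
\end{lem}

\begin{proof}
The function $\rho=\ln\cosh r$ is smooth on $X$.
Let $N=\nabla\rho=\tanh r\cdot p$ and $\nu=\dive N$.
By \eqref{hess},
\begin{align*}
	\Hess\rho(\nabla u,\nabla u)\ge Q:=\sech^2r\,|\nabla_pu|^2+|\nabla^\perp u|^2.
\end{align*}
Fix a smooth function $\zeta$ of $r$ which is zero for $r\le D$ and one for $r\ge D+1$,
and let $N'=\zeta\,(p\nu)\,p$.
By Lemma~\ref{third}, $\nu$, $\nabla\nu$, and $\dive N'$ are bounded.
Define a vector field $Z$ by
\begin{align*}
	\la Z,v\ra=\Rea\la\nabla_vu,\nabla_Nu+\tfrac12\nu u\ra
	-\tfrac12L\la N,v\ra-\tfrac14|u|^2\la N',v\ra,
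\end{align*}
where $L=|\nabla u|^2+\la Vu,u\ra-k^2|u|^2$.
With $g=(S-k^2)u=f+i\eta u$ and an orthonormal frame $(e_j)$, the product rule gives
\begin{align*}
	\dive Z={}&\Hess\rho(\nabla u,\nabla u)
	+\Rea\sum\nolimits_j\la\nabla_{e_j}u,R^E(e_j,N)u\ra\\
	&+\tfrac12\Rea\la\nabla_{\nabla\nu-N'}u,u\ra
	-\tfrac12\la(\nabla_NV)u,u\ra-\tfrac14(\dive N')|u|^2\\
	&-\Rea\la g,\nabla_Nu+\tfrac12\nu u\ra.
\end{align*}
The curvature term involves only $\nabla^\perp u$, since $N$ is a multiple of $p$.
The field $\nabla\nu-N'$ is perpendicular to $p$ for $r\ge D+1$.
Hence the second and third terms are bounded by $C|u|Q^{1/2}$, and
\begin{align}\label{divz}
	\dive Z\ge\tfrac12Q-C|u|^2-C|g|(|\nabla u|+|u|).
\end{align}
In case (II), we have on $\partial B$ that
\begin{align*}
	\la Z,p\ra=\tfrac12\tanh D\,\big(|\nabla_pu|^2+k^2|u|^2-|\nabla^\perp u|^2-\la Vu,u\ra\big)
	+\tfrac12\nu\Rea\la\nabla_pu,u\ra.
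\end{align*}
The boundary condition implies $\int_{\partial B}|\nabla^\perp u|^2\le C\int_{\partial B}|u|^2$.
For large $k$, we therefore have $\int_{\partial B}w\la Z,p\ra\ge\beta/C$, where
\begin{align*}
	\beta=\int_{\partial B}(|\nabla_pu|^2+k^2|u|^2).
\end{align*}
In case (I), we put $\beta=0$.

Both $wZ$ and its divergence are integrable, and the outer normal of $Y$ is $-p$.
Hence $\int_Y\dive(wZ)\le-\beta/C$.
Moreover, $|\nabla w|\le k^{-2}w$ and $|Z|\le C(|\nabla u|^2+k^2|u|^2)$.
We insert \eqref{divz}, using that $\eta\le1/k$ and that $|\nabla u|^2\le CQ$ on $\supp f$, and obtain
\begin{align}\label{mor3}
	\int_YwQ+\beta\le C\Big(\|u\|_w^2+\|f\|^2+k^{-2}\int_Yw|\nabla u|^2\Big).
\end{align}
Let $\psi$ be one of the functions $w$ or $w\sech^2r$, so that $|\nabla\psi|\le3\psi$.
Pairing \eqref{equa} with $\psi u$, integrating by parts, and taking real parts gives
\begin{align}\label{mor4}
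	\Big|\int_Y\psi(k^2|u|^2-|\nabla u|^2)\Big|
	\le\frac12\int_Y\psi|\nabla u|^2+C(\|u\|_w^2+\|f\|^2)+\beta.
\end{align}
For $\psi=w$, this shows that
$k^{-2}\int_Yw|\nabla u|^2\le C(\|u\|_w^2+\|f\|^2)+2k^{-2}\beta$.
For large $k$, the last term is absorbed in \eqref{mor3},
and we get the bounds for $\int_YwQ$, $\beta$, and $\int_Yw\omega$.
For $\psi=w\sech^2r$, we have $\psi|\nabla u|^2\le wQ$, and \eqref{mor4} completes the proof of \eqref{mor1}.

Finally, $\eta\int|u|^2=|\operatorname{Im}\int\la f,u\ra|\le\|f\|\,\|u\|_{L^2(B)}$ in case (I).
Thus \eqref{mor2} follows from \eqref{mor1}.
\end{proof}

\section{Outgoing and incoming amplitudes}
\label{secamp}

We now move the centre away and observe solutions near $x_0$.
Let $k\ge2$, $0\le\eta\le1$, and $d(o,x_0)\ge4D$.
A \emph{wave} with centre $o$ and parameters $k,\eta$ is a smooth section $u$ over $\{r>D\}$
with $(S-k^2-i\eta)u=0$, such that $u$ and $\nabla u$ are square integrable.
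If $u$ is a solution and $d(x_0,\gamma x_0)\ge4D$, then $\gamma^*u$ is a wave with centre $\gamma^{-1}x_0$.

We measure the size of a wave behind $x_0$, as seen from $o$, by
\begin{align*}
	\tau(u)&=\int_{\{r>D\}}\omega(y)\,e^{-d(x_0,y)-M\ex(x_0,y)}\dv(y),\\
	\alpha(u)&=\frac\eta k\int_{\{r>D\}}|u(y)|^2\,e^{-M\ex(x_0,y)}\dv(y),
\end{align*}
with $\omega$ as in \eqref{dens}.
The \emph{outgoing} and \emph{incoming amplitudes} of $u$ are
\begin{align*}
	a^\pm=\tfrac12e^{\mp ikr}\big(u\pm(ik)^{-1}\nabla_pu\big).
\end{align*}
Then $|a^\pm|^2\le\omega$ and
\begin{align}\label{deco}
	u=e^{ikr}a^++e^{-ikr}a^-,\qquad
	\nabla_pu=ik(e^{ikr}a^+-e^{-ikr}a^-).
\end{align}

We will use the following form of the Riemann--Lebesgue lemma.
Let $k_n\to\infty$, and let $\psi_n$ be real functions
whose gradients converge in $C^1_{\loc}$ to a vector field without zeros.
If $F_n\to F$ in $L^1$, with supports in a fixed compact set, then
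\begin{align}\label{rile}
	\int e^{ik_n\psi_n}F_n\to0.
\end{align}
Indeed, it suffices to consider $F_n=F\in C^1_c$, and then one integration by parts gives the claim.

\begin{lem}\label{limit}
Let $(u_n)$ be a sequence of waves with $k_n\to\infty$, $d(o_n,x_0)\to\infty$, and $\tau(u_n)\le K$.
After passing to a subsequence, we have:
\begin{enumerate}
\item\label{lima}
$r_n-r_n(x_0)$ converges in $C^2_{\loc}$ to a Busemann function $r$;
\item\label{limb}
$a_n^\pm$ converges in $L^2_{\loc}(X)$ to $a^\pm\in H^1_{\loc}(X)$, and $\|a^\pm\|_{H^1(B')}^2\le CK$;
\item\label{limc}
the measure $\mu=(|a^+|^2+|a^-|^2)\dv$ is invariant under the flow of $\nabla r$,
and $\int_A|u_n|^2\to\mu(A)$ for each bounded Borel set $A$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion was noted after Lemma~\ref{third}.
Since $\ex(x_0,y)\le2d(x_0,y)$, the integrals of $\omega_n$ over any fixed compact set are bounded,
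and the integrals over $B_{3D}(x_0)$ are at most $CK$.

We drop the index $n$ for a moment.
We have
\begin{align*}
	\nabla^*\nabla=-\nabla_p\nabla_p-h\nabla_p+(\nabla^\perp)^*\nabla^\perp,
\end{align*}
and $(\nabla^\perp)^*$ commutes with multiplication by functions of $r$.
The equation for $u$ therefore gives
\begin{equation}\label{radi}
\begin{split}
	\nabla_pa^\pm={}&-\frac h2(a^\pm-e^{\mp2ikr}a^\mp)\\
	&\pm\frac1{2ik}\Big((V-i\eta)e^{\mp ikr}u+(\nabla^\perp)^*(e^{\mp ikr}\nabla^\perp u)\Big).
\end{split}
\end{equation}
For a vector field $v\perp p$, commuting $\nabla_v$ with $\nabla_p$ gives
\begin{align*}
	\nabla_va^\pm={}&e^{\mp ikr}\nabla_vu\pm\frac1{2ik}\nabla_p(e^{\mp ikr}\nabla_vu)\\
	&\pm\frac1{2ik}e^{\mp ikr}\big(\nabla_{[v,p]}u+R^E(v,p)u\big).
\end{align*}
Let $\psi$ be a cut off function with support in a coordinate domain over which $E$ is trivialized.
We apply the last formula to the fields $v=\partial_j-\la\partial_j,p\ra p$,
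which are bounded in $C^1$ by \eqref{hess}.
Together with \eqref{radi}, we obtain
\begin{align}\label{fg}
	\partial_j(\psi a^\pm)=F_j+k^{-1}\sum\nolimits_l\partial_lG_{jl},
	\qquad
	\|F_j\|^2+\|G_{jl}\|^2\le C_\psi\int_{\supp\psi}\omega.
\end{align}
By Plancherel's theorem, the part of $\psi a_n^\pm$ with frequencies larger than $\lambda$
has $L^2$-norm $O(\lambda^{-1}+k_n^{-1})$.
Hence the sequence $(\psi a^\pm_n)$ is precompact in $L^2$.
In the limit, the terms with $G_{jl}$ disappear from \eqref{fg},
so that the limit belongs to $H^1$, with the corresponding bound.
A diagonal argument gives \eqref{limb}.

By \eqref{rile}, the oscillating term in \eqref{radi} tends to zero weakly,
and the second line tends to zero in the sense of distributions.
Hence $\nabla_pa^\pm=-\frac h2a^\pm$ in the limit.
This means that $\dive(|a^\pm|^2p)=0$, and so $\mu$ is invariant.
The last assertion follows from \eqref{deco} and \eqref{rile}.
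\end{proof}

\section{Orthogonality of amplitudes}
\label{secort}

In this section, we use in an essential way that waves are square integrable.
We fix $\chi\in C^\infty_c(B')$ with $0\le\chi\le1$ and $\chi=1$ on $B$.

\begin{lem}\label{wron}
Let $u_1$ and $u_2$ be waves with the same parameters $k,\eta$,
and suppose that $|p_1-p_2|\le s\le1$ on $B'$.
Then, for both choices of sign,
\begin{multline*}
	\Big|\int\chi\big(\la a_1^\pm,a_2^\pm\ra-e^{\mp2ik(r_1-r_2)}\la a_1^\mp,a_2^\mp\ra\big)\Big|\\
	\le C(s+k^{-1})\sqrt{\tau(u_1)\tau(u_2)}+C\sqrt{\alpha(u_1)\alpha(u_2)}.
\end{multline*}
\end{lem}

\begin{proof}
Let $\vf_t$ be the flow of $p_1$, and let $\mathcal T$ be the union of the $\vf_t(B')$ with $t\ge0$.
Put $q=p_1-p_2$ and $d=d(x_0,\cdot)$.
By Lemma~\ref{angle}, we have on $\mathcal T$ that
\begin{align}\label{tube}
	r_1,r_2\ge2D,\qquad |q|\le Cse^{-d},\qquad \ex_1(x_0,\cdot),\,\ex_2(x_0,\cdot)\le C,
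\end{align}
and also $|q|\le1$.
By the Schwarz inequality,
\begin{equation}\label{schw}
\begin{split}
	I:=\int_{\mathcal T}e^{-d}\sqrt{\omega_1\omega_2}&\le C\sqrt{\tau(u_1)\tau(u_2)},\\
	\frac\eta k\int_{\mathcal T}|u_1||u_2|&\le C\sqrt{\alpha(u_1)\alpha(u_2)}.
\end{split}
\end{equation}
The smooth function
\begin{align*}
	\Phi(y)=\int_0^{r_1(y)}\chi(\vf_{-t}y)\,dt
\end{align*}
is bounded and has support in $\mathcal T$.
The times which contribute lie in an interval of length at most $4D$ and satisfy $t\ge d(y)-2D$.
Since $\vf_{-t}$ contracts $p_1^\perp$, we have
\begin{align}\label{gphi}
	\nabla\Phi=\chi p_1+v_0,\qquad\text{where $v_0\perp p_1$ and $|v_0|\le Ce^{-d}$.}
\end{align}

The \emph{Wronskian} of $u_1$ and $u_2$ is the complex one-form
\begin{align*}
	J(v)=\la\nabla_vu_1,u_2\ra-\la u_1,\nabla_vu_2\ra.
\end{align*}
It is integrable, and its divergence is $-2i\eta\la u_1,u_2\ra$.
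Let $\theta=e^{\mp ik(r_1-r_2)}$.
The function $\theta\Phi$ and its gradient are bounded,
so that there is no contribution from infinity in the divergence formula
\begin{align}\label{flux}
	\int\theta J(\nabla\Phi)\mp ik\int\theta\Phi J(q)=2i\eta\int\theta\Phi\la u_1,u_2\ra.
\end{align}

We begin with the second integral.
The field $v=p_1+p_2$ is perpendicular to $q$, and hence $\theta$ is constant along $v$.
Let $\kappa=|q|^2/|v|^2$.
Then $v_1=q-\kappa v$ is perpendicular to $p_1$, $v_2=q+\kappa v$ is perpendicular to $p_2$,
and $|v_1|,|v_2|\le2|q|$.
In terms of these fields,
\begin{align*}
	J(q)=\kappa\,v\big(\la u_1,u_2\ra\big)+\la\nabla_{v_1}u_1,u_2\ra-\la u_1,\nabla_{v_2}u_2\ra.
\end{align*}
The last two terms involve only tangential derivatives and are bounded by $C|q|\sqrt{\omega_1\omega_2}$.
In the first, we integrate by parts along $v$:
\begin{align*}
	\int\theta\Phi\kappa\,v\big(\la u_1,u_2\ra\big)=-\int\theta\dive(\Phi\kappa v)\la u_1,u_2\ra.
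\end{align*}
Since $\Phi$, $\nabla\Phi$, $U_1$, and $U_2$ are bounded on $\mathcal T$,
we have $|\dive(\Phi\kappa v)|\le C|q|$.
By \eqref{tube}, we conclude that
\begin{align}\label{seco}
	\Big|\int\theta\Phi J(q)\Big|\le CsI.
\end{align}

For the first integral, we use \eqref{gphi}.
The component of $v_0$ along $p_2$ is at most $|q||v_0|$.
Therefore
\begin{align*}
	|J(v_0)|\le C(1+ks)e^{-d}\sqrt{\omega_1\omega_2}.
\end{align*}
Furthermore, by \eqref{deco},
\begin{align*}
	J(p_1)&=\la\nabla_{p_1}u_1,u_2\ra-\la u_1,\nabla_{p_2}u_2\ra-\la u_1,\nabla_qu_2\ra\\
	&=2ik\big(e^{ik(r_1-r_2)}\la a_1^+,a_2^+\ra-e^{-ik(r_1-r_2)}\la a_1^-,a_2^-\ra\big)
	-\la u_1,\nabla_qu_2\ra,
\end{align*}
and the last term is at most $ks\sqrt{\omega_1\omega_2}$ on $B'$.
Hence $\int\theta J(\nabla\Phi)$ equals $\pm2ik$ times the integral in the statement,
up to an error of at most $C(1+ks)I$.
We insert this and \eqref{seco} into \eqref{flux}, divide by $2k$, and apply \eqref{schw}.
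\end{proof}

\section{Periodicity implies the main estimate}
\label{secper}

\begin{prop}\label{key}
There are constants $k_0$ and $C_0$ such that every solution with $k\ge k_0$ satisfies
$\|u\|_w\le C_0\|f\|$.
In particular, problem {\rm(II)} has only the trivial solution for $k\ge k_0$.
\end{prop}

\begin{proof}
Otherwise there are solutions $u_n$ with $k_n\ge n$, $\|u_n\|_w=1$, and $\|f_n\|\le1/n$.
We will choose constants $K$, $s$, and $T$, in this order, and then let $n$ tend to infinity.

\emph{Step 1: Mass and cost.}
Here $r=d(x_0,\cdot)$.
For $\gamma\in\Gamma$ with $r(\gamma x_0)\ge4D$, define the weight, the mass, and the cost of $\gamma$ by
\begin{align*}
	w_n(\gamma)=e^{-r(\gamma x_0)/k_n^2},\quad
	\mu_n(\gamma)=\int_{\gamma B}|u_n|^2,\quad
	c_n(\gamma)=\tau(\gamma^*u_n)+n\alpha(\gamma^*u_n).
\end{align*}
We apply Lemma~\ref{count}.\ref{cnta} and Lemma~\ref{count}.\ref{cntb} with $\ve=k_n^{-2}$.
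Together with Lemma~\ref{mora}, they give
\begin{align}\label{cost}
	\sum_\gamma w_n(\gamma)c_n(\gamma)\le C\int_Yw\,\omega_n+Cnk_n\eta_n\int_Y|u_n|^2\le C.
\end{align}
Let $\Gamma_n$ be the set of $\gamma$ with $r(\gamma x_0)\ge\frac12\ln k_n$.
The balls $\gamma B$ with $\gamma\in\Gamma_n$ cover $\{r\ge\frac12\ln k_n+D\}$,
and, by \eqref{mor1}, the integral of $w|u_n|^2$ over the rest of $Y$ is at most $C/k_n$.
For large $n$, we therefore have
\begin{align}\label{mass}
	\sum_{\gamma\in\Gamma_n}w_n(\gamma)\mu_n(\gamma)\ge1/C.
\end{align}

\emph{Step 2: Choice of a base point.}
Let $K,T\ge1$.
Call $\delta\in\Gamma$ \emph{good} if $c_n(\delta)\le K\mu_n(\delta)$, and \emph{bad} otherwise.
Call $\delta$ a \emph{descendant} of $\gamma\in\Gamma_n$ if
\begin{align*}
	\ex(\gamma x_0,\delta x_0)\le4D\quad\text{and}\quad|d(\gamma x_0,\delta x_0)-T|\le2D.
\end{align*}
If $n$ is large, depending on $T$, then descendants satisfy $r(\delta x_0)\ge4D$ and $w_n(\gamma)\le2w_n(\delta)$.
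Let $\beta_n(\gamma)$ be the sum of the masses of the bad descendants of $\gamma$.
By Lemma~\ref{count}.\ref{cntc} and \eqref{cost},
\begin{align*}
	\sum_{\gamma\in\Gamma_n}w_n(\gamma)\beta_n(\gamma)
	\le C\sum_{\delta\text{ bad}}w_n(\delta)\mu_n(\delta)\le C/K.
\end{align*}
Comparing with \eqref{cost} and \eqref{mass}, we find a constant $K_0\ge1$, independent of $K$ and $T$,
and elements $\gamma_n\in\Gamma_n$ with $\mu_n(\gamma_n)>0$ and
\begin{align}\label{base}
	c_n(\gamma_n)+K\beta_n(\gamma_n)\le K_0\mu_n(\gamma_n).
\end{align}
From now on, $K=2K_0$.

\emph{Step 3: There are many good descendants.}
The waves $\tilde u_n=\mu_n(\gamma_n)^{-1/2}\gamma_n^*u_n$ satisfy $\tau(\tilde u_n)\le K_0$,
and their centres leave every bounded set.
We pass to a subsequence as in Lemma~\ref{limit}.
From here on, $r$ denotes the limiting Busemann function, $\xi$ its point at infinity,
$\vf_t$ the flow of $p=\nabla r$, and $a^\pm$ and $\mu$ the limiting amplitudes and measure.
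Then $\mu(\vf_TB)=\mu(B)=1$.

Let $\mathcal D$ be the finite set of $\delta\in\Gamma$ such that $\delta B$ meets $\vf_TB$.
For $\delta\in\mathcal D$, there is an $x\in B$ with $d(\delta x_0,\vf_Tx)<D$.
Hence
\begin{align*}
	|d(x_0,\delta x_0)-T|<2D\quad\text{and}\quad r(\delta x_0)-r(x_0)>T-2D,
\end{align*}
so that $\gamma_n\delta$ is a descendant of $\gamma_n$ for large $n$.
Since $\vf_{-T}$ does not increase distances, we also have
\begin{align}\label{back}
	d(\vf_{-T}(\delta x_0),x_0)<2D.
\end{align}
After passing to a further subsequence, each $\gamma_n\delta$ with $\delta\in\mathcal D$
is either good for all $n$ or bad for all $n$.
By \eqref{base}, the sum of the $\mu(\delta B)$ over the bad ones is at most $K_0/K=1/2$.
Let $\mathcal G\subseteq\mathcal D$ be the set of good ones with $\mu(\delta B)>0$.
Since the translates of $B$ cover $X$,
\begin{align}\label{good}
	\sum_{\delta\in\mathcal G}\mu(\delta B\cap\vf_TB)\ge1/2.
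\end{align}
On the other hand, $H^1(B')$ embeds into $L^{2m/(m-1)}(B')$.
By Lemma~\ref{limit}.\ref{limb} and H\"older's inequality,
we have $\mu(A)\le CK_0\vol(A)^{1/m}$ for all Borel sets $A\subseteq B$.
The measure $\mu$ is invariant under $\vf_{-T}$, which contracts volumes.
As $m\ge2$, we get
\begin{align*}
	\mu(\delta B\cap\vf_TB)=\mu(\vf_{-T}(\delta B)\cap B)\le CK_0e^{-T/2}.
\end{align*}
Together with \eqref{good}, this shows that
\begin{align}\label{many}
	|\mathcal G|\ge e^{T/2}/(CK_0).
\end{align}

\emph{Step 4: Two descendants look alike.}
For $\delta\in\mathcal G$, let $u_{\delta,n}$ be the positive multiple of $\delta^*\tilde u_n$
with $\int_B|u_{\delta,n}|^2=1$.
Since $\gamma_n\delta$ is good,
\begin{align}\label{gode}
	\tau(u_{\delta,n})\le K\quad\text{and}\quad\alpha(u_{\delta,n})\le K/n.
\end{align}
The amplitudes of these waves converge to $a_\delta^\pm=\mu(\delta B)^{-1/2}\delta^*a^\pm$.
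Their radial fields converge to $p_\delta=\delta^*p$, the gradient of a Busemann function of $\delta^{-1}\xi$.
By Lemma~\ref{limit}.\ref{limb} and \eqref{hess},
we have $\|a_\delta^\pm\|^2_{H^1(B')}\le CK$ and $|\nabla p_\delta|\le b$.
By the theorems of Rellich and Arzel\`a--Ascoli,
the triples $(a_\delta^+,a_\delta^-,p_\delta)$ lie in a compact subset of
$L^2(B')\times L^2(B')\times C^0(\bar B')$ which does not depend on $T$.
Given $0<s\le1/2$, we can therefore divide $\mathcal G$ into a number of classes
which is bounded independently of $T$, such that each class has diameter at most $s$ in each component.

By \eqref{back}, the point at distance $T$ on the ray from $x_0$ to $\delta^{-1}\xi$
lies within $2D$ of $\delta^{-1}x_0$.
Hence at most $C$ elements of $\mathcal G$ have the same value of $\delta^{-1}\xi$.
In view of \eqref{many}, if $T$ is sufficiently large in terms of $s$,
then some class contains elements $\delta_1,\delta_2$ with $\delta_1^{-1}\xi\ne\delta_2^{-1}\xi$.
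We index the corresponding objects by $1$ and $2$.
Then the vector field $p_1-p_2$ has no zeros.

\emph{Step 5: The contradiction.}
For large $n$, the waves $u_{1,n}$ and $u_{2,n}$ satisfy the assumption of Lemma~\ref{wron}
with $2s$ in place of $s$.
Since $p_1-p_2$ has no zeros, the oscillating term there tends to zero as $n\to\infty$, by \eqref{rile}.
Using \eqref{gode}, we obtain
\begin{align*}
	\Big|\int\chi\la a_1^\pm,a_2^\pm\ra\Big|\le CKs.
\end{align*}
Now $\int_B(|a_1^+|^2+|a_1^-|^2)=1$, and therefore
\begin{align*}
	1\le\sum_\pm\int\chi|a_1^\pm|^2
	\le\sum_\pm\Big(\Big|\int\chi\la a_1^\pm,a_2^\pm\ra\Big|+s\|a_1^\pm\|_{L^2(B')}\Big)
	\le CKs.
\end{align*}
Neither $C$ nor $K$ depends on $s$ or $T$.
We arrive at a contradiction by choosing $s$ sufficiently small.
\end{proof}

\section{Absence of gaps and of singular spectrum}
\label{secpro}

Let $k_0$ be as in Proposition~\ref{key} and large enough for Lemma~\ref{mora}.

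\begin{proof}[Proof of Theorem~\ref{lap}]
For $f\in C^\infty_c(B,E)$, the section $u=(S-k^2-i\eta)^{-1}f$ is a solution of (I).
Since $w\sech^2r\ge\sech^3r$, Proposition~\ref{key} and \eqref{mor1} give
\begin{align*}
	k^2\int_X\sech^3r\,|u|^2\le C\|f\|^2.
\end{align*}
Hence $\|1_\Omega(S-k^2-i\eta)^{-1}1_B\|\le C'_\Omega/k$ for every bounded domain $\Omega$.
By periodicity, such a bound also holds for each translate of $B$, with the same $k_0$.
Finitely many of these translates cover $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Lambda>k_0^2$.
By Theorem~\ref{lap} and Stone's formula,
the spectral measure of any compactly supported $f\in L^2(X,E)$
is absolutely continuous on $(k_0^2,\infty)$, with bounded density.
Such $f$ are dense, and \eqref{abco} follows.

Suppose now that $k\ge k_0$ and $k^2\notin\sigma(S)$.
Let $S_Y$ be the realization of $S$ on $Y=X\setminus B$ with Dirichlet boundary condition.
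By the decomposition principle \cite{DL},
its essential spectrum is contained in $\sigma(S)$:
a singular Weyl sequence for $S_Y$ tends to zero locally and can be cut off near $\partial B$.
Hence $k^2$ is either an eigenvalue of $S_Y$ or belongs to its resolvent set.
In the first case, an eigensection is a non-trivial solution of (II).
In the second, we extend $u_0$ to a smooth section with compact support in $Y$, and then
\begin{align*}
	u=u_0-(S_Y-k^2)^{-1}(S-k^2)u_0
\end{align*}
is a non-trivial solution of (II).
Both cases contradict Proposition~\ref{key}.
This proves \eqref{half}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{beso}]
By Theorem~\ref{main}.\ref{half}, it remains to count the gaps below $\Lambda$.
We follow Br\"uning and Sunada \cite{BS}.
The group $\hat\Gamma$ acts properly and cocompactly on $X$ and is word hyperbolic.
With the help of a cut off function, $L^2(X,E)$ embeds equivariantly and isometrically into $\ell^2(\hat\Gamma)\otimes L^2(X,E)$.
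Under this embedding, invariant operators with smooth kernel and finite propagation
become elements of $C^*_r(\hat\Gamma)\otimes\mathcal K$, where $\mathcal K$ denotes the compact operators.
By the finite propagation speed of the wave equation, $F(S)$ is a norm limit of such operators for each $F\in C_c(\R)$.
In particular, the spectral projection $P_\lambda$ of $S$ for $(-\infty,\lambda)$
belongs to this algebra if $\lambda\notin\sigma(S)$.

The canonical trace is faithful, so that $\tr P_\lambda$ takes different values on different gaps.
For $\lambda\le\Lambda$, these values are bounded by $e^{\Lambda}\tr e^{-S}<\infty$.
It therefore suffices to show that the image of $K_0(C^*_r(\hat\Gamma))$ under the trace is discrete in $\R$.

By Mineyev and Yu \cite{MY}, the Baum--Connes assembly map
$K_0^{\hat\Gamma}(X)\to K_0(C^*_r(\hat\Gamma))$ is an isomorphism.
Here $X$ is a classifying space for proper actions of $\hat\Gamma$.
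Since it is cocompact, $K_0^{\hat\Gamma}(X)$ is finitely generated.
By L\"uck \cite{Lu}, the trace takes rational values on the image of the assembly map.
Hence the image of the trace is a finitely generated subgroup of $\Q$, and thus discrete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cove}]
Let $\lambda\ge\Lambda$ and $\ve>0$.
By Theorem~\ref{main}.\ref{half}, there is an $f\in C^\infty_c(X)$ with $\|(S-\lambda)f\|<\ve\|f\|$.
Let $\supp f\subseteq B_R(x_0)$.
Any ball of radius larger than $R+D$ contains a $\Gamma$-translate of $B_R(x_0)$.
If $R(O_1)>R+D$, then a translate of $f$ therefore descends to a test function on $O_1$
which satisfies the same inequality.
Hence the distance of $\lambda$ to $\sigma(S_1)$ is less than $\ve$.
Both assertions follow.
\end{proof}

\end{document}
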